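# Key polynomials and the convergence of Igusa integrals over local fields of positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove, without resolution of singularities, that over a local field of positive characteristic $|f|^{-s}$ is locally integrable for every $s$ below the log canonical threshold of $f$, and that no larger bound holds over all finite extensions of the field.

## 0. Introduction

Let $f$ be a polynomial or an analytic function over a non-archimedean local field $K$, and let $x$ be a zero of $f$. Write $\sigma_K(f,x)$ for the supremum of the real numbers $s$ such that $|f|^{-s}$ is integrable near $x$. This number governs the half-plane of convergence of Igusa's zeta function and the growth of the number of solutions of $f\equiv 0$ modulo high powers of a uniformizer. In characteristic $0$ it has been understood since the work of Igusa ([Ig], [De], [VZ]). Computing the integral on a resolution of singularities gives

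$$\operatorname{lct}_x(f)=\inf_{K'}\ \sigma_{K'}(f,x),\tag{$*$}$$

where $K'$ runs over the finite extensions of $K$ and the log canonical threshold is computed over an algebraic closure.

In characteristic $p$ resolution is not available, and the zeta function is not known to be rational. Special classes of polynomials can be handled directly ([Zu]). The transfer principles of Cluckers, Gordon and Halupczok ([CGH]) treat a fixed polynomial with integer coefficients when $p$ is large.

For arbitrary $f$ and $p$ much less is known. Glazer and Hendel ([GH]) proved that $\sigma_K(f,x)>0$ and gave, for regular functions, a lower bound depending on the degrees. Zhu ([Zh]) extended to characteristic $p$ the formula of Mustaţă ([Mu]) for the dimensions of jet schemes. However, counting their points with Bézout's theorem only gives $\sigma_K(f,x)\geqslant \operatorname{lct}(f)-\log_q d$ for $f$ of degree $d$ over $\mathbb F_q$, which says nothing when $d\geqslant q$. Aizenbud, Gourevitch, Kazhdan and Sayag ([AGKS]) pass from jet schemes to integrability by assuming resolution. To our knowledge, whether $(*)$ holds in characteristic $p$ has remained open.

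One step of our proof resembles San Saturnino's construction of Puiseux expansions for valuations of rank $1$ ([SS]), which rests on the key polynomials of [HOS]. Its principle is that the expansion in powers of a key polynomial computes a truncation of the valuation, and that Taylor's formula identifies this truncation with the Gauss valuation of a disc. The Puiseux expansion can therefore be cut at the radius of the disc and continued freely. We prove an analogue in $n$ variables at once, the tower of simple extensions being replaced by the Frobenius extension $F^p\subset F$. The defect may prevent exact key polynomials from existing. For the valuations we meet, approximate ones always exist, and they cost an arbitrarily small part of the radius.

In this article we prove $(*)$ over every local field of positive characteristic, for all ideals of analytic functions. We deduce it from a volume estimate that is uniform in families. We do not prove that the zeta function is rational, nor that the infimum in $(*)$ is attained.

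The first part recalls the link between thresholds and arcs. In the second, we attach a valuation to a sequence of sets of large measure. The third introduces key bases and produces a large polydisc around that valuation. In the fourth, we state and prove the volume estimate. The last part contains $(*)$ and applications to congruences and to direct images of measures.

**Notations.** Let $K=\mathbb F_q((t))$, of characteristic $p$, and $\mathcal O=\mathbb F_q[[t]]$. Let $k$ be an algebraic closure of $K$, with the valuation $v$ such that $v(t)=1$, and put $|z|=q^{-v(z)}$. The Haar measure $\mu$ on $K^n$ is normalized by $\mu(\mathcal O^n)=1$.

We use variables $X=(X_1,\dots,X_n)$ and $U=(U_1,\dots,U_n)$, and parameters $T=(T_1,\dots,T_l)$. For an $n$-tuple $g$ of functions of $n$ variables, $\operatorname{Jac}g$ is its Jacobian determinant.

Every ideal $\mathfrak a$ comes with a finite set of generators. We write $v(\mathfrak a(x))$ for the least value of a generator at $x$, and $|\mathfrak a(x)|=q^{-v(\mathfrak a(x))}$. For $\mathfrak a\subset k[T,X]$ and $a\in k^l$, the ideal of $k[X]$ obtained by setting $T=a$ is $\mathfrak a(a)$.

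For $m\in\mathbb N^r$ and $c\in\mathbb R^r$ we put $\|m\|=\max m_j$ and $\langle c,m\rangle=\sum c_jm_j$. For a multi-index $\alpha$, we put $|\alpha|=\sum\alpha_j$.

## 1. Log canonical thresholds and arcs

**Definition 1.1.** A **divisor over** $x_0\in k^n$ is a prime divisor $E$ on a normal variety $Y$, together with a birational morphism $\pi:Y\to\mathbb A^n_k$ such that $\pi(E)=\{x_0\}$. Its **log discrepancy** is $A(E)=1+\operatorname{ord}_E(\operatorname{Jac}\pi)$. The function $\operatorname{ord}_E$ extends by continuity to $k[[X-x_0]]$.

Given ideals $\mathfrak a_1,\dots,\mathfrak a_r$ and real numbers $c_j>0$, the product $\prod\mathfrak a_j^{c_j}$ is **log canonical at** $x_0$ if
$$A(E)\geqslant\sum_j c_j\operatorname{ord}_E(\mathfrak a_j)$$
for every divisor $E$ over $x_0$. The **log canonical threshold** of an ideal $\mathfrak a$ is
$$\operatorname{lct}_{x_0}(\mathfrak a)=\inf_E \frac{A(E)}{\operatorname{ord}_E(\mathfrak a)}.$$

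For $L\geqslant1$, let $J_L=(k[s]/s^L)^n$, an affine space of dimension $nL$. If $W\subset J_L$ is closed and irreducible, $\operatorname{ord}_W(f)$ denotes the order of $f$ along a general arc whose truncation lies in $W$. The following result is due to Ein, Lazarsfeld and Mustaţă in characteristic $0$ ([ELM]), and to Zhu in general.

**Theorem 1.2** ([Zh]). *Let $W\subset J_L$ be closed and irreducible, with all its points congruent to $x_0$ modulo $s$. There are a divisor $E$ over $x_0$ and an integer $b\geqslant1$ such that $\operatorname{ord}_W=b\operatorname{ord}_E$ and $\operatorname{codim}W\geqslant bA(E)$.*

**Remark 1.3.** One usually allows every $E$ whose centre contains $x_0$. This gives the same notions. Indeed, by [Zh], $b\operatorname{ord}_E$ is the order along a closed cylinder of codimension $bA(E)$. Imposing the origin $x_0$ raises this codimension by at most $n$, and $b$ can be taken arbitrarily large.

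**Proposition 1.4.** *Let $\mathfrak a_1,\dots,\mathfrak a_r\subset k[T,X]$ be such that $\prod\mathfrak a_j(a_0)^{c_j}$ is log canonical at $x_0$. Let $a\in k[[s]]^l$ and $\psi\in k[[s]][U]^n$ satisfy $a\equiv a_0$ and $\psi\equiv x_0$ modulo $s$. Suppose that $f(a,\psi)\equiv0 \pmod{s^{m_j}}$ for all $j$ and all $f\in\mathfrak a_j$. Then*
$$\operatorname{ord}_s\operatorname{Jac}\psi(0)\geqslant\langle c,m\rangle .$$

*Proof:* Let $e$ be the left-hand side, which we may suppose finite, and take $L>\|m\|$. The tuple $\psi$ defines a morphism $J_L\to J_L$. Its differential at $0$ is multiplication by the Jacobian matrix of $\psi$ at $0$, so it has rank at least $nL-e$. The closure $Z$ of its image is therefore irreducible of dimension at least $nL-e$. Every $\gamma\in Z$ satisfies $\gamma(0)=x_0$ and $f(a(s),\gamma(s))\equiv0\pmod{s^{m_j}}$ for $f\in\mathfrak a_j$.

We now make the parameter constant by rescaling $s$, as in [Mu]. Let $\mathcal Z\subset\mathbb A^1\times J_L$ be the closure of
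$$\{(\zeta,\gamma(\zeta s))\mid \zeta\neq0,\ \gamma\in Z\}.$$
It is irreducible of dimension $\dim Z+1$, and it contains $(0,x_0)$. Its fibre over $\zeta=0$ thus has a component $W$ with $\dim W\geqslant\dim Z$.

The closed conditions $\gamma(0)=x_0$ and $f(a(\zeta s),\gamma(s))\equiv0\pmod{s^{m_j}}$ hold on $\mathcal Z$. Hence $\operatorname{ord}_W(\mathfrak a_j(a_0))\geqslant m_j$, and Theorem 1.2 gives
$$e\geqslant\operatorname{codim}W\geqslant bA(E)\geqslant\sum_j c_j\operatorname{ord}_W(\mathfrak a_j(a_0))\geqslant\langle c,m\rangle.\qquad\square$$

## 2. Construction of the limit valued field

Fix positive integers $N_i\to\infty$ and a non-principal ultrafilter $\mathcal U$ on $\mathbb N$. For a sequence $z=(z_i)$ in $k$, put
$$w(z)=\lim_{\mathcal U}\frac{v(z_i)}{N_i}\in[-\infty,+\infty].$$

**Definition 2.1.** The **limit field** $M$ is the quotient of the ring of sequences with $w(z)>-\infty$ by the ideal of those with $w(z)=+\infty$.

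This is the usual construction of an asymptotic field, going back to A. Robinson. The field $M$ is perfect, and $w$ is a valuation on it with value group $\mathbb R$. The constant sequences form a copy of $k$ on which $w$ is trivial. Bounded sequences have $w\geqslant0$.

**Remark 2.2.** Let $\mathfrak M\subset M$ be the set of classes of sequences tending to $0$ along $\mathcal U$. It is stable under sums, products and multiplication by $k$. It contains every element with $w>0$, and it does not contain $1$.

**Lemma 2.3.** *Let $K'/K$ be finite and $D\geqslant1$. There is a constant $C$ such that, for all $g_1,\dots,g_n\in K'[X]$ of degree at most $D$ and all real numbers $\rho_1,\dots,\rho_n,\eta$,*
$$\mu\{x\in K^n\mid v(g_j(x))\geqslant\rho_j\ \text{for all } j,\ \ v(\operatorname{Jac}g(x))\leqslant\eta\}\leqslant C\,q^{\eta-\sum\rho_j}.$$

*Proof:* Choose a basis $e_1,\dots,e_d$ of $K'/K$ with $v(e_h)\geqslant0$. By equivalence of norms, there is $C_0$ such that the coordinates of any $z\in K'$ have value at least $v(z)-C_0$. Write $g_j=\sum_h e_hg_{j,h}$ with $g_{j,h}\in K[X]$.

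Let $x$ belong to the set under consideration. By multilinearity, one of the $d^n$ maps $G=(g_{1,h_1},\dots,g_{n,h_n})$ satisfies $v(\operatorname{Jac}G(x))\leqslant\eta$. Moreover $G(x)$ lies in the box $\{v(z_j)\geqslant\rho_j-C_0\}$, whose measure is at most $q^{nC_0-\sum\rho_j}$.

By Bézout's theorem, a fibre of $G$ has at most $D^n$ points where $\operatorname{Jac}G\neq0$. The change of variables formula then gives the lemma with $C=(dDq^{C_0})^n$. $\square$

Let $k_0\subset k$ be a countable perfect subfield. Let $(a_i)$ be a bounded sequence in $K^l$, with class $a\in M^l$. We put $F_0=k_0(a^{1/p^\infty})$, a perfect subfield of $M$.

**Proposition 2.4.** *Let $\kappa\in\mathbb R$, and let $S_i$ be measurable subsets of a fixed ball of $K^n$ with $\mu(S_i)\geqslant q^{-(\kappa+o(1))N_i}$. One can choose points $y_i\in S_i$ whose class $y\in M^n$ has the following properties:*

1. *the coordinates of $y$ are algebraically independent over $F_0$;*
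2. *for all nonzero $g_1,\dots,g_n\in F_0(y)$, the Jacobian being taken with respect to $y$,*
$$\sum_j w(g_j)\leqslant\kappa+w(\operatorname{Jac}g).$$

*Proof:* The ring $\mathcal P=k_0[T^{1/p^\infty},X]$ is countable. For $g\in\mathcal P^n$ and rational numbers $\rho_j,\eta$ with $\sum\rho_j-\eta>\kappa$, consider the sets
$$B_i=\{x\in K^n\mid v(g_j(a_i,x))\geqslant\rho_jN_i\ \text{for all }j,\ \ v(\operatorname{Jac}g(a_i,x))\leqslant\eta N_i\}.$$
The polynomials $g_j(a_i,X)$ have bounded degree, and their coefficients lie in a finite extension of $K$ independent of $i$. Lemma 2.3 therefore gives $\mu(B_i)/\mu(S_i)\to0$.

Enumerate these countably many sequences of sets as $(B_i^1),(B_i^2),\dots$. Let $h(i)$ be the largest $h\leqslant i$ such that $S_i\not\subset B^1_i\cup\dots\cup B_i^h$. Then $h(i)\to\infty$. Choose $y_i\in S_i$ outside $B^1_i\cup\dots\cup B_i^{h(i)}$. We claim that, for every $g\in\mathcal P^n$,
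$$\sum_j w(g_j(a,y))\leqslant\kappa+w(\operatorname{Jac}g(a,y))\quad\text{in }\mathbb R\cup\{\infty\}.\tag{2.1}$$
Otherwise there would be rationals $\rho_j<w(g_j(a,y))$ and $\eta>w(\operatorname{Jac}g(a,y))$ with $\sum\rho_j-\eta>\kappa$. Then $y_i$ would lie in the corresponding $B_i$ for infinitely many $i$, contrary to its choice. Clearing denominators, we see that (2.1) holds for all tuples in $F_0[X]$.

(1): Suppose that a nonzero $P\in F_0[X]$ vanishes at $y$, and take it of least degree. As $F_0$ is perfect and $P$ is not a $p$-th power, some $\partial P/\partial X_j$ is nonzero. By minimality it does not vanish at $y$. The tuple obtained from $(X_1,\dots,X_n)$ by replacing $X_j$ with $P$ then contradicts (2.1).

(2): The inequality says that $\operatorname{Jac}g/\prod g_j$ has value at least $-\kappa$. This quotient is the coefficient of $d\log g_1\wedge\dots\wedge d\log g_n$ on $dy_1\wedge\dots\wedge dy_n$. If $g_j=P_j/Q_j$, then $d\log g_j=d\log P_j-d\log Q_j$, so multilinearity reduces the claim to (2.1). $\square$

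## 3. Key bases and Taylor expansions

We first recall the one-variable picture. If $Q$ is a key polynomial for a valuation $\nu$, the $Q$-adic expansion defines a truncation $\nu_Q$. This truncation is recovered from the divided derivatives by
$$\nu_Q(h)=\min_\alpha\{\nu(\partial_\alpha h)+\alpha\varepsilon\},$$
where $\varepsilon$ is the radius attached to $Q$ ([SS], §§4–5). We need an approximate version of this in several variables.

In this section $F_0\subset M$ is a perfect subfield and $F=F_0(y_1,\dots,y_n)\subset M$ is purely transcendental over it. For $g\in F^n$ with $\operatorname{Jac}g\neq0$, put
$$\lambda(g)=\sum_j w(g_j)-w(\operatorname{Jac}g).$$
We assume that $\Lambda=\sup_g\lambda(g)$ is finite. This number plays the role of the log discrepancy of $w$. It is a form of Temkin's Kähler seminorm ([Te]); see also [Ca].

**Definition 3.1.** Let $\delta>0$. A **$\delta$-key basis** of $F$ is a tuple $g$ with $\operatorname{Jac}g\ne0$ and $\lambda(g)\geqslant\Lambda-\delta$.

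Such a tuple exists for every $\delta>0$; we fix one. Since $F_0$ is perfect and the $dg_j$ form a basis of $\Omega_{F/F_0}$, the tuple $g$ is a separating transcendence basis and a $p$-basis of $F$. For every $e\geqslant 1$, each $h\in F$ thus has a unique **standard expansion of level** $e$,
$$h=\sum_{I\in\{0,\dots,p^e-1\}^n}h_I^{p^e}g^I,\qquad h_I\in F.$$
We write $D_j=g_j\,\partial/\partial g_j$.

**Lemma 3.2.** *For every $h\in F$:*

1. $w(D_jh)\geqslant w(h)-\delta$;
2. *every term of the standard expansion of level $e$ of $h$ has value at least $w(h)-n(p^e-1)\delta$.*

*Proof:* (1): Suppose $D_jh\neq0$, and let $g'$ be obtained from $g$ by replacing $g_j$ with $h$. Then $\operatorname{Jac}g'=(\partial h/\partial g_j)\operatorname{Jac}g$, so
$$\lambda(g')=\lambda(g)+w(h)-w(D_jh).$$
We conclude from $\lambda(g')\leqslant\Lambda\leqslant\lambda(g)+\delta$.

(2): The operators $D_j$ are $F^p$-linear and $D_jg^I=I_jg^I$. At level $1$ this gives
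$$h_I^pg^I=\prod_{j=1}^n\bigl(1-(D_j-I_j)^{p-1}\bigr)h ,$$
and (1) shows that this has value at least $w(h)-n(p-1)\delta$.

The expansion of level $e+1$ is obtained by expanding, at level $1$, each coefficient $h_I$ of the expansion of level $e$. As $h_I$ is raised to the power $p^e$, this loses at most $p^en(p-1)\delta$ more. The assertion follows by induction. $\square$

**Remark 3.3.** Let $b\in F^p(g_i\mid i\neq j)$. Then $D_j(g_j-b)=g_j$, so $w(g_j-b)\leqslant w(g_j)+\delta$. In other words, up to $\delta$, nothing more can be gained by subtracting a truncation from $g_j$. It is an approximate last key polynomial for this extension of degree $p$.

Since $F/F_0(g)$ is separable and algebraic, there is a unique morphism of $F_0$-algebras
$$\tau:F\to F[[U]],\qquad \tau(h)=\sum_\alpha\tau_\alpha(h)U^\alpha,$$
such that $\tau_0(h)=h$ and $\tau(g_j)=g_j(1+U_j)$. The coefficient of $U_j$ in $\tau(h)$ is $D_jh$.

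**Proposition 3.4.** *For all $h\in F$ and $\alpha\in\mathbb N^n$,*
$$w(\tau_\alpha(h))\geqslant w(h)-np\delta\,|\alpha| .$$

*Proof:* Let $\alpha\ne0$, and let $e$ be minimal with $p^e>\max\alpha_j$, so that $p^e\leqslant p|\alpha|$. Modulo $(U_1^{p^e},\dots,U_n^{p^e})$ we have $\tau(h_I)^{p^e}\equiv h_I^{p^e}$. Therefore
$$\tau_\alpha(h)=\sum_I\binom{I}{\alpha}h_I^{p^e}g^I,$$
and Lemma 3.2 (2) applies. $\square$

The next statement is analogous to the partial Puiseux expansion of [SS].

**Proposition 3.5.** *Suppose that $w(y_i)\geqslant0$ for all $i$, and let $\eta>0$. There is $\psi\in M[U]^n$ such that:*

1. *$\psi(0)=y$, and all the other coefficients of $\psi$ have positive value;*
2. *if $f\in F_0[X]$ has coefficients of value $\geqslant0$, all the coefficients of $f(\psi)$ have value at least $\min\{w(f(y)),1\}$;*
3. $w(\operatorname{Jac}\psi(0))\leqslant\Lambda+\eta$.

*Proof:* Put $\delta_1=\eta/2n$ and work with a $\delta$-key basis, where $\delta=\delta_1/np$. Choose $\xi\in M$ with $w(\xi)=2\delta_1$, and define
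$$\varphi_i(U)=\tau(y_i)(\xi U)\in M[[U]].$$
By Proposition 3.4, the coefficient of $U^\alpha$ in $\varphi_i$ has value at least $\delta_1|\alpha|$. By the same proposition, all the coefficients of $f(\varphi)=\tau(f(y))(\xi U)$ have value at least $w(f(y))$.

Let $\psi$ be the truncation of $\varphi$ at a degree $D\geqslant\max\{1,1/\delta_1\}$. Then (1) holds. The coefficients of $\varphi-\psi$ have value at least $1$, hence so do those of $f(\varphi)-f(\psi)$. This gives (2). Finally,
$$\operatorname{Jac}\psi(0)=\xi^n\det(D_jy_i)=\xi^n\,\frac{g_1\cdots g_n}{\operatorname{Jac}g}$$
has value $\eta+\lambda(g)\leqslant\eta+\Lambda$. $\square$

## 4. The volume theorem

In this section $\mathfrak a_1,\dots,\mathfrak a_r$ are ideals of $K[T,X]$, the numbers $c_1,\dots,c_r$ are positive, and $(a_0,x_0)\in K^l\times K^n$.

**Theorem 4.1.** *Suppose that $\prod\mathfrak a_j(a_0)^{c_j}$ is log canonical at $x_0$. For every $\varepsilon>0$ there is an integer $h\geqslant 1$ such that, for all $a\in a_0+t^h\mathcal O^l$ and all $m\in\mathbb N^r$,*
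$$\mu\{x\in x_0+t^h\mathcal O^n\mid v(\mathfrak a_j(a,x))\geqslant m_j\ \text{for all }j\}\leqslant q^{-\langle c,m\rangle+\varepsilon\|m\|}.$$

**Remark 4.2.** The hypothesis concerns the single parameter $a_0$, while the conclusion is uniform near $a_0$. Over $\mathbb C$, uniformity of this kind is the semicontinuity theorem of Demailly and Kollár ([DK]).

*Proof:* Suppose that the theorem fails for some $\varepsilon$. For each $i\geqslant1$ we obtain $a_i\in a_0+t^i\mathcal O^l$ and $m^{(i)}\in\mathbb N^r$ such that the corresponding set $S_i\subset x_0+t^i\mathcal O^n$ satisfies
$$\mu(S_i)>q^{-\langle c,m^{(i)}\rangle+\varepsilon N_i},\qquad N_i=\|m^{(i)}\|.$$
Since $\mu(S_i)\leqslant q^{-ni}$, we have $N_i\to\infty$. After passing to a subsequence, $m^{(i)}/N_i$ converges to some $\theta\in[0,1]^r$. With
$$\kappa=\langle c,\theta\rangle-\varepsilon,$$
we get $\mu(S_i)\geqslant q^{-(\kappa+o(1))N_i}$.

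Form the limit field $M$ for the sequence $(N_i)$. Let $k_0$ be a countable perfect subfield of $k$ containing the coefficients of the generators of the $\mathfrak a_j$. Proposition 2.4 provides $y\in M^n$, algebraically independent over $F_0=k_0(a^{1/p^\infty})$, for which $\Lambda\leqslant\kappa$. The coordinates of $a-a_0$ and $y-x_0$ lie in $\mathfrak M$. Moreover $w(f(a,y))\geqslant\theta_j$ for every generator $f$ of $\mathfrak a_j$.

Fix $\eta>0$ and let $\psi$ be given by Proposition 3.5. For every generator $f$ of $\mathfrak a_j$, all the coefficients of $f(a,\psi)$ have value at least $\theta_j$. In addition $w(\operatorname{Jac}\psi(0))\leqslant\kappa+\eta$.

We now specialize $\psi$ to a family of arcs. Fix an integer $Q\geqslant1$ and $\varpi\in M$ with $w(\varpi)=1/Q$. Let $m_j$ be the largest integer strictly less than $Q\theta_j$ if $\theta_j>0$, and let $m_j=0$ otherwise. Let $e$ be the smallest integer strictly greater than $Q(\kappa+\eta)$. Let $B\subset M$ be the $k$-algebra generated by the following finitely many elements:

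- $\varpi$, the coordinates of $a-a_0$, and the coefficients of $\psi-x_0$;
- the coefficients of $\varpi^{-m_j}f(a,\psi)$, for each $j$ with $\theta_j>0$ and each generator $f$ of $\mathfrak a_j$;
- $\varpi^e/\operatorname{Jac}\psi(0)$.

All of them lie in $\mathfrak M$. By Remark 2.2, they generate a maximal ideal $\mathfrak n$ of $B$.

The ring $B$ is a domain of finite type over $k$, and $\varpi\neq0$. So there is an irreducible curve in $\operatorname{Spec}B$ that passes through $\mathfrak n$ and is not contained in $V(\varpi)$. Normalizing this curve and completing, we obtain a morphism of $k$-algebras $B\to k[[s]]$. It sends $\mathfrak n$ into $(s)$, and $\varpi$ to an element of finite order $b\geqslant1$.

The images of $a$ and $\psi$ satisfy the hypotheses of Proposition 1.4 with the exponents $bm_j$. The image of $\operatorname{Jac}\psi(0)$ has order at most $be$. Hence $e\geqslant\sum c_jm_j$, and so
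$$Q(\kappa+\eta)+1\geqslant\sum_j c_j(Q\theta_j-1).$$
Letting $Q\to\infty$ and then $\eta\to0$, we find $\kappa\geqslant\langle c,\theta\rangle$. This contradicts the definition of $\kappa$. $\square$

## 5. Integrability results

Let $\mathfrak a=(f_1,\dots,f_d)$ be a nonzero ideal generated by convergent power series over $K$ that vanish at $0$. For a finite extension $K'/K$, equipped with its normalized absolute value, $\sigma_{K'}(\mathfrak a)$ is the supremum of the $s$ such that $|\mathfrak a|^{-s}$ is integrable near $0$ in $K'^n$. Through étale coordinates, this setting includes ideals on a smooth variety at a rational point.

**Theorem 5.1.** *We have $\sigma_K(\mathfrak a)\geqslant\operatorname{lct}_0(\mathfrak a)$. More precisely,*
$$\operatorname{lct}_0(\mathfrak a)=\inf_{K'/K\ \mathrm{finite}}\sigma_{K'}(\mathfrak a).$$

*Proof:* Put $c=\operatorname{lct}_0(\mathfrak a)$; for the first inequality we may assume $c>0$. After rescaling $X$ and the $f_j$, we may suppose that the $f_j$ have coefficients in $\mathcal O$ tending to $0$.

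Fix $\varepsilon>0$ and $D\geqslant1$. Let $P_1,\dots,P_d$ be generic polynomials of degree less than $D$, whose coefficients are the parameters $T$, and put
$$\mathfrak b=(P_1,\dots,P_d)+(X_1,\dots,X_n)^D .$$
For $z\in\mathcal O^n$, let $a(z)$ be the list of Taylor coefficients of order less than $D$ of the $f_j$ at $z$. It depends continuously on $z$. In $k[[X]]$ the ideal $\mathfrak b(a(0))$ contains $\mathfrak a$, so $\mathfrak b(a(0))^c$ is log canonical at $0$.

Apply Theorem 4.1 at $(a(0),0)$, which gives an integer $h$. Choose a ball $V\subset\mathcal O^n$ around $0$ on which $a(z)\equiv a(0)\pmod{t^h}$. Let $m$ be large and put $\nu=\lceil m/D\rceil$. For $z\in V$ and $x\in t^\nu\mathcal O^n$,
$$v(\mathfrak a(z+x))\geqslant m\ \Longrightarrow\ v(\mathfrak b(a(z),x))\geqslant m .$$
Since $V$ is a union of at most $q^{n\nu}$ cosets of $t^\nu\mathcal O^n$, we obtain
$$\mu\{x\in V\mid v(\mathfrak a(x))\geqslant m\}\leqslant q^{n}\,q^{-(c-\varepsilon-n/D)m}.$$
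Thus $\sigma_K(\mathfrak a)\geqslant c-\varepsilon-n/D$, and so $\sigma_K(\mathfrak a)\geqslant c$. The same argument applies to every $K'$.

The opposite inequality is the classical computation. Let $E\subset Y$ be a divisor over $0$, with morphism $\pi$, and put $b=\operatorname{ord}_E(\mathfrak a)$. Choose a general point of $E$, and a finite extension $K'$ over which this point, $Y$, $E$ and $\pi$ are defined.

Near this point $Y$ is smooth, and it has $K'$-analytic coordinates $u$ in which $E=\{u_1=0\}$. There $|\operatorname{Jac}\pi|$ is a constant multiple of $|u_1|^{A(E)-1}$, and $|\pi(u)|\leqslant C|u_1|$. Cutting each $f_j$ at degree $b$, we see that $|\mathfrak a(\pi(u))|\leqslant C'|u_1|^b$.

The map $\pi$ is injective outside a set of measure zero. So the integral of $|\mathfrak a|^{-s}$ over any neighbourhood of $0$ is bounded below by a positive multiple of $\int|u_1|^{A(E)-1-sb}\,du$, taken over a small ball. This diverges for $s\geqslant A(E)/b$. Hence $\sigma_{K'}(\mathfrak a)\leqslant A(E)/\operatorname{ord}_E(\mathfrak a)$. $\square$

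**Corollary 5.2.** *Let $\mathfrak a\subset\mathcal O[X]$ be a nonzero ideal defining a scheme $Z$, and put $c=\inf_{x\in Z(\mathcal O)}\operatorname{lct}_x(\mathfrak a)$.*

1. *For every $c'<c$ there is $C$ such that $\#Z(\mathcal O/t^m)\leqslant C\,q^{(n-c')m}$ for all $m$.*
2. *Igusa's zeta function $\int_{\mathcal O^n}|\mathfrak a|^s\,d\mu$ converges absolutely and is holomorphic for $\operatorname{Re}s>-c$.*

*Proof:* We have $\#Z(\mathcal O/t^m)=q^{nm}\mu\{x\in\mathcal O^n\mid v(\mathfrak a(x))\geqslant m\}$. Cover the compact set $Z(\mathcal O)$ by finitely many balls given by Theorem 4.1. Outside these balls $v(\mathfrak a)$ is bounded. This proves (1), and (2) follows by summing over $m$. $\square$

We end with direct images of measures. In characteristic $0$, results of the following type are due to Aizenbud and Avni ([AA]) and to Glazer, Hendel and Sodin ([GHS]). The passage from jets to $L^\rho$ estimates in characteristic $p$ is the step for which [AGKS] assumes resolution.

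Let $\phi:\mathbb A^n\to\mathbb A^r$ be a polynomial map over $K$ whose ideal $\mathfrak j$ of Jacobian minors of size $r$ is nonzero. Let $x_0\in K^n$, and let $\mathfrak a$ be the ideal generated by the coordinates of $\phi-\phi(x_0)$.

**Proposition 5.3.**

1. *We have $\operatorname{lct}_{x_0}(\mathfrak a)\geqslant r$ if and only if, for every finite $K'/K$ and every $\rho\in(1,\infty)$, there is a ball $V\subset K'^n$ around $x_0$ such that $\phi_*(\mu|_V)$ has a density in $L^\rho$.*
2. *If $\mathfrak a^r\mathfrak j^\eta$ is log canonical at $x_0$ for some $\eta>0$, then $\phi_*(\mu|_V)$ has a continuous density for every small ball $V$ around $x_0$.*

*Proof:* We may suppose that $x_0=0$ and that $\phi$ has coefficients in $\mathcal O$. Let $V=t^h\mathcal O^n$ and $V_N=\{x\in V\mid v(\mathfrak j(x))=N\}$.

There are $C,\beta>0$, independent of $h$, such that $\mu\{x\in V\mid v(\mathfrak j(x))\geqslant N\}\leqslant Cq^{-\beta N}$. Indeed, this holds on $\mathcal O^n$ for any nonzero polynomial, by induction on $n$ and factorization in the last variable. In particular, the $V_N$ cover $V$ up to a set of measure zero.

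Put $N'=N+h+1$ and $m=N+N'$. The set $V_N$ is a union of cosets $x+t^{N'}\mathcal O^n$. At such an $x$, the Smith normal form gives $d\phi(x)=\Delta P$. Here $\Delta$ is an integral square matrix with $v(\det\Delta)=N$, and $P:\mathcal O^n\to\mathcal O^r$ is surjective. As $t^N\Delta^{-1}$ is integral,
$$\phi(x+t^{N'}u)=\phi(x)+t^{N'}\Delta\,\bigl(Pu+tR(u)\bigr)$$
for some polynomial map $R$ over $\mathcal O$.

By Hensel's lemma, $u\mapsto Pu+tR(u)$ sends the Haar measure of $\mathcal O^n$ to that of $\mathcal O^r$. Also $t^{N'}\Delta\mathcal O^r\supset t^m\mathcal O^r$. So $\phi_*(\mu|_{V_N})$ has a density $H_N$ that is supported in $\phi(V)$ and constant on the cosets of $t^m\mathcal O^r$:
$$H_N(z)=q^{rm}\,\mu\{x\in V_N\mid \phi(x)\equiv z \bmod t^m\}.$$

(1): Suppose $\operatorname{lct}_0(\mathfrak a)\geqslant r$. Apply Theorem 4.1 to the ideal $(\phi-T)$ with exponent $r$. For $h$ large it gives $\|H_N\|_\infty\leqslant q^{\varepsilon m}$. Since $\|H_N\|_1\leqslant Cq^{-\beta N}$, we get
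$$\|H_N\|_\rho^\rho\leqslant C'q^{(2\varepsilon(\rho-1)-\beta)N}.$$
If $2\varepsilon(\rho-1)<\beta$, the series $\sum H_N$ converges in $L^\rho$. The same argument works over every $K'$.

Conversely, if the density lies in $L^\rho$, Hölder's inequality gives $\sigma_{K'}(\mathfrak a)\geqslant r(1-1/\rho)$. Letting $\rho\to\infty$ and applying Theorem 5.1, we obtain $\operatorname{lct}_0(\mathfrak a)\geqslant r$.

(2): Apply Theorem 4.1 to the ideals $(\phi-T)$ and $\mathfrak j$, with exponents $(r,\eta)$ and with $2\varepsilon<\eta$. For $h$ large it gives
$$\|H_N\|_\infty\leqslant q^{-\eta N+\varepsilon(2N+h+1)}.$$
So $\sum H_N$ is a uniformly convergent series of locally constant functions, and its sum is continuous. $\square$
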